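\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}
\newtheorem*{proposition}{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{^{\mathsf T}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title{Saari's homographic conjecture for the $N$-body problem\\
with general masses under all but finitely many\\ homogeneous potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Saari's homographic conjecture asserts that a motion of $N$ bodies under the potential $U=\sum m_im_j/r_{ij}^{\alpha}$ is homographic whenever the configurational measure $\mu=I^{\alpha/2}U$ is constant, where $I$ is the moment of inertia. We prove it in the plane and in space, for every $N$ and all positive masses, when $\alpha>0$ is irrational, and also when $\alpha>0$ is rational and lies outside a finite set that depends only on $N$. For the same exponents, every motion with constant $I$ is a relative equilibrium. For the logarithmic potential we prove both statements for every $N$ and almost all masses. We do not decide whether the Newtonian exponent $\alpha=1$ belongs to the finite set.

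The proof treats the coupling constants of the pairs as first integrals of a larger system, and maximizes a weighted sum of their logarithms over all motions with constant $\mu$. Irrationality of $\alpha$ forces the maximizing motion to be homographic, and the angular momentum carries this property back to the given motion.
\end{abstract}

\section{Saari's homographic conjecture}

Consider $N\ge3$ bodies with masses $m_i>0$ and positions $q_i\in\R^d$, which obey $m_i\ddot q_i=\partial U/\partial q_i$ with
\begin{equation}\label{eq:U}
U=\sum_{i<j}\frac{m_im_j}{r_{ij}^{\alpha}},\qquad r_{ij}=|q_i-q_j|,\qquad \alpha>0 .
\end{equation}
By a motion we mean a collision-free solution on an open time interval, in the center of mass frame. With $M=\sum m_i$, the moment of inertia and the configurational measure are
\begin{equation}\label{eq:I}
I=\frac1M\sum_{i<j}m_im_jr_{ij}^2,\qquad \mu=I^{\alpha/2}U .
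\end{equation}
A motion is \emph{homographic} if every ratio $r_{ij}/\sqrt I$ is constant. Such a motion obviously has constant $\mu$. Donald Saari conjectured the converse in 2005 \cite{Saari2005}. This is the homographic conjecture. It extends his conjecture of 1970 \cite{Saari1970}, that a Newtonian motion with constant $I$ is a relative equilibrium.

The conjecture of 1970 was proved for three equal masses in the plane by Christopher McCord \cite{McCord}, and for three arbitrary masses in any dimension by Richard Moeckel \cite{Moeckel1,Moeckel2}. Ayan Mitra and Phuong Cao recently treated four equal masses in the plane \cite{MC}, and Qinglong Zhou treated the planar circular restricted problem \cite{Zhou}. Tanya Schmah and Cristina Stoica proved versions for generic vector fields \cite{SS}, which do not decide any given potential. Gareth Roberts gave counterexamples with a negative mass, and others for $\alpha=2$ \cite{Roberts}.

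On the homographic conjecture, Florin Diacu, Ernesto P\'erez-Chavela and Manuele Santoprete studied collinear motions \cite{DPS}. With Toshiaki Fujiwara they settled many classes of three-body motions, and total-collision motions of $N$ bodies for $\alpha<2$ \cite{DFPS}. Fujiwara, Hiroshi Fukuda, Hiroshi Ozaki and Tetsuya Taniguchi proved the conjecture for the planar three-body problem with $\alpha=1,2$, first for equal masses \cite{FFOT1,FFOT2} and then for general masses \cite{FFOT3}. In \cite{FFOT2} they posed the problem of general $\alpha$ and expected it to need a new method. General proofs of both conjectures were announced in two preprints \cite{Tibboel}. We have not verified them and do not use them. Apart from these announcements, we know of no $\alpha>0$ and $N\ge4$ for which either conjecture has been proved for all masses, even in the plane.

In this paper we prove the following.

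\begin{theorem}\label{th:irr}
Let $\alpha>0$ be irrational. For every $N$ and all positive masses, a motion with constant $\mu$ in the plane or in space is homographic. The same holds in every dimension $d$ for motions with non-constant $I$.
\end{theorem}

\begin{theorem}\label{th:fin}
For every $N$ there is a finite set $\mathcal E_N$ of rational numbers, independent of the masses and of $d$, such that the conclusions of Theorem~\ref{th:irr} hold for every $\alpha>0$ outside $\mathcal E_N$.
\end{theorem}

\begin{corollary}
Let $d\le3$ and $\alpha\notin\mathcal E_N\cup\{2\}$. For all positive masses, a motion with constant $I$ is a relative equilibrium, that is, a uniform rigid rotation.
\end{corollary}

The conjecture is stated in \cite{FFOT3} for $\alpha=0$ as well, with
\begin{equation}\label{eq:log}
U=-\sum_{i<j}m_im_j\log r_{ij},\qquad \mu=-\sum_{i<j}m_im_j\log\bigl(r_{ij}/\sqrt I\,\bigr).
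\end{equation}
This is the gravitational potential of a two-dimensional world. Here the masses can play the role of the irrational exponent.

\begin{theorem}\label{th:log}
For the potential \eqref{eq:log}, the conclusions of Theorem~\ref{th:irr} and of the Corollary hold for all positive masses outside finitely many quadrics $\sum_{i<j}n_{ij}m_im_j=0$. The coefficients $n_{ij}$ of each quadric are integers, not all zero.
\end{theorem}

In section~\ref{sec:eq} we separate the size from the rest of the motion. In section~\ref{sec:nec} we write the condition $\mu=$ constant as a semialgebraic condition in a larger phase space, where the couplings $m_im_j$ are free. Section~\ref{sec:max} contains the new step, the maximization over the couplings. The theorems are proved in section~\ref{sec:proof}, and section~\ref{sec:disc} discusses what remains open.

\section{Equations of motion}\label{sec:eq}

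Let $n=N-1$. Choose a basis of $\{\xi\in\R^N:\sum m_i\xi_i=0\}$ that is orthonormal for the product $\sum m_i\xi_i\eta_i$. Let $\varepsilon_i\in\R^n$ be the column formed by the $i$-th components of the basis vectors. Then
\begin{equation}\label{eq:eps}
\sum m_i\varepsilon_i=0,\qquad \sum m_i\varepsilon_i\varepsilon_i\T=1 .
\end{equation}
A configuration with center of mass at the origin is written uniquely as $q_i=q\varepsilon_i$, with a $d\times n$ matrix $q$. We use the inner product $\langle a,b\rangle=\tr(a\T b)$. Then $I=|q|^2$, and the equation of motion is $\ddot q=\nabla U(q)$.

For a pair $e=\{i,j\}$ with $i<j$, put $\varepsilon_e=\varepsilon_i-\varepsilon_j$ and $g_e=m_im_j$. The points $\varepsilon_i$ are the vertices of a non-degenerate simplex. Hence a symmetric $n\times n$ matrix $B$ is determined by the numbers $\varepsilon_e\T B\varepsilon_e$. Also, every combination of the $\varepsilon_e\varepsilon_e\T$ with positive coefficients is positive definite.

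Write $q=Ru$ with $R=\sqrt I$ and $|u|=1$, so that $\mu=U(u)$. Put
\begin{equation}\label{eq:xyA}
\beta=\frac\alpha2,\qquad x_e=|u\varepsilon_e|^2,\qquad y_e=\frac{g_ex_e^{-\beta}}{\mu},\qquad
A=\sum_e\frac{y_e}{x_e}\,\varepsilon_e\varepsilon_e\T .
\end{equation}
Thus $x_e=r_e^2/I$, and $y_e$ is the share of the pair $e$ in the potential. We have $\sum y_e=1$, $\nabla U(u)=-\alpha\mu\,uA$ and $\langle uA,u\rangle=1$. By \eqref{eq:I}, the condition $|u|=1$ means
\begin{equation}\label{eq:sumx}
\sum_e g_ex_e=M .
\end{equation}

Introduce a time $\sigma$ by $d\sigma/dt=1/I$, and let $P=R_\sigma/R$. Then $\dot q=(Pu+u_\sigma)/R$, and one more differentiation gives
\begin{equation}\label{eq:sigma}
u_{\sigma\sigma}+(P_\sigma-P^2)\,u=R^{2-\alpha}\,\nabla U(u).
\end{equation}
Since $\langle u,u_\sigma\rangle=0$, the inner product with $u_\sigma$ gives Saari's relation \cite{Saari2005},
\begin{equation}\label{eq:saari}
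\frac12\frac{d}{d\sigma}|u_\sigma|^2=R^{2-\alpha}\,\frac{d\mu}{d\sigma}.
\end{equation}

\section{Necessary condition}\label{sec:nec}

Suppose that $\mu$ is constant. By \eqref{eq:saari}, $k=|u_\sigma|$ is constant. If $k=0$, then $u$ is constant and the motion is homographic. So let $k>0$. We use the time $s=k\sigma$, denote $d/ds$ by a prime, and put
\[
v=u',\qquad p=R'/R,\qquad \rho=\alpha\mu R^{2-\alpha}/k^2 .
\]
Equation \eqref{eq:sigma} becomes $u''+(p'-p^2)u=-\rho\,uA$. Its inner product with $u$ gives $p'=1+p^2-\rho$. Therefore $z=(u,v,y,p,\rho)$ solves
\begin{equation}\label{eq:sys}
\begin{gathered}
u'=v,\qquad v'=-u-\rho\,u(A-1),\qquad y_e'=-\beta y_e\frac{x_e'}{x_e},\\
p'=1+p^2-\rho,\qquad \rho'=(2-\alpha)p\rho ,
\end{gathered}
\end{equation}
where $x_e=|u\varepsilon_e|^2$, $x_e'=2(u\varepsilon_e)\cdot(v\varepsilon_e)$, and $A$ is given by \eqref{eq:xyA}. It also satisfies
\begin{equation}\label{eq:adm}
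|u|^2=1,\qquad |v|^2=1,\qquad \sum_e y_e=1\qquad\text{for all }s .
\end{equation}

From now on we regard the $y_e$ as \emph{independent variables}. Then \eqref{eq:sys} is a rational vector field $D$ on the open set
\[
\mathcal M=\{z:\ x_e>0,\ y_e>0\text{ for all }e,\ \rho>0\}.
\]
The couplings $g_e$ do not appear in $D$. They return, up to a common factor, as the values of the first integrals
\begin{equation}\label{eq:kappa}
\kappa_e=y_ex_e^{\beta}.
\end{equation}
The angular momentum $c=vu\T-uv\T$ is another first integral, because $A$ is symmetric.

The pair $b=(p,\rho)$ obeys a closed system. If $\alpha\neq2$, then $\rho$ is constant only for the stationary solution $b=(0,1)$, which corresponds to constant $I$.

We call a trajectory of $D$ in $\mathcal M$ \emph{admissible} if it satisfies \eqref{eq:adm}. We call a point admissible if it lies on such a trajectory. The description of such conditions by repeated Lie derivatives is standard; see \cite{Moeckel1,SS}.

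\begin{lemma}\label{lem:alg}
The admissible points form a closed semialgebraic subset of $\mathcal M$. They are defined by finitely many equations that are polynomial in $\alpha$, the $\varepsilon_i$, $z$ and the $1/x_e$.
\end{lemma}

\begin{proof}
Trajectories are analytic. So a point is admissible if and only if $D^jf$ vanishes there for all $j\ge0$ and for $f=|u|^2-1$, $|v|^2-1$, $\sum y_e-1$. These functions belong to the Noetherian ring generated over $\Q$ by $\alpha$, the entries of the $\varepsilon_i$ and of $z$, and the $1/x_e$. Finitely many of them generate the same ideal as all of them.
\end{proof}

Theorem~\ref{th:irr} will follow from the next statement, in which the couplings are arbitrary.

\begin{proposition}
Let $\alpha>0$ be irrational, and let $z(s)$ be an admissible trajectory. Assume that $d\le3$ or that $b(s)\not\equiv(0,1)$. Then $v=Ju$ for a constant antisymmetric matrix $J$. In particular, all $x_e$ are constant.
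\end{proposition}

\section{Maximizing the couplings}\label{sec:max}

We use the following facts on semialgebraic sets \cite[Chapter 2]{BCR}.
\begin{itemize}
\item[(S1)] A set defined from polynomial equations and inequalities over $\R$ by logical operations and real quantifiers is semialgebraic (Tarski--Seidenberg).
\item[(S2)] A semialgebraic set is a finite union of cells, each the image of an open cube under an analytic semialgebraic embedding. In particular, an infinite semialgebraic set contains a non-constant analytic arc whose coordinates are algebraic functions of the parameter.
\item[(S3)] A semialgebraic set has the same dimension as its Zariski closure. A projection with finite fibers preserves its dimension.
\end{itemize}

\subsection{The extremal trajectory}

Let $\alpha>0$ be irrational. Fix an admissible trajectory $z_0(s)$ on an open interval $T$, and let $b(s)$ be its $(p,\rho)$-component. Let $X$ be the set of admissible points that have the same angular momentum $c$ as $z_0$. Let $X_b$ be the part of $X$ on which $(p,\rho)=b$. The set $X$ is semialgebraic, closed in $\mathcal M$, and invariant under $D$.

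Choose numbers $\ell_e>0$ that are linearly independent over the countable field $\Q(\beta)$, and define the first integral
\begin{equation}\label{eq:Phi}
\Phi=\sum_e\ell_e\log\kappa_e=\sum_e\bigl(\ell_e\log y_e+\beta\ell_e\log x_e\bigr).
\end{equation}
Since $\beta$ is irrational, the $N(N-1)$ weights $\ell_e,\ \beta\ell_e$ are positive and linearly independent over $\Q$.

\begin{lemma}\label{lem:ext}
There is a trajectory $z_*(s)$, $s\in T$, such that for every $s\in T$ the point $z_*(s)$ maximizes $\Phi$ on $X_{b(s)}$.
\end{lemma}

\begin{proof}
On $X$ we have $|u|=|v|=1$ and $y_e\le1$, and \eqref{eq:sumx} gives $x_e\le M/g_e$. So every term of \eqref{eq:Phi} is bounded above. Hence an inequality $\Phi\ge a$ keeps all $x_e$ and $y_e$ away from zero. It follows that $X\cap\{\Phi\ge a,\ b\in K\}$ is a compact subset of $\mathcal M$ for every compact set $K\subset\{\rho>0\}$.

A trajectory that starts in $X_{b(s_1)}$ at time $s_1$ stays in $X$, keeps its value of $\Phi$, and has $(p,\rho)=b(s)$. By the compactness just shown, it exists on all of $T$. Thus for $s_1,s_2\in T$ the flow is a bijection from $X_{b(s_1)}$ to $X_{b(s_2)}$ that preserves $\Phi$.

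The set $X_{b(s_1)}$ contains $z_0(s_1)$. By compactness again, $\Phi$ attains a maximum on it. The trajectory of a maximum point has the required property.
\end{proof}

\subsection{Logarithmic differentials}

Let $F$ be a field generated over $\R$ by finitely many real analytic functions on an interval, and let $\delta$ be its transcendence degree. The K\"ahler differentials of $F$ over $\R$ form an $F$-vector space $\Omega_F$ of dimension $\delta$. We say that $\sum a_j\,df_j\in\Omega_F$ \emph{vanishes along the curve} if the function $\sum a_jf_j'$ is zero. If $\delta\ge1$, then $F$ contains a non-constant function $f$, and $df$ does not vanish along the curve. Hence
\begin{equation}\label{eq:ker}
\text{the forms vanishing along the curve span a space of dimension at most }\max(\delta-1,0).
\end{equation}

The next lemma is classical. It is the residue argument used by James Ax \cite{Ax}, and we recall the proof.

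\begin{lemma}\label{lem:ax}
Suppose that $\sum\gamma_j\,df_j/f_j=dh$ in $\Omega_F$, with $\gamma_j\in\R$, $f_j\in F\setminus\{0\}$ and $h\in F$. Then $\sum\theta(\gamma_j)\,df_j/f_j=0$ for every $\Q$-linear map $\theta:\R\to\Q$.
\end{lemma}

\begin{proof}
Let $a$ be a common denominator of the $\theta(\gamma_j)$, and put $f=\prod f_j^{a\theta(\gamma_j)}$. We must show that $df=0$. Otherwise $f$ belongs to a transcendence basis $f,t_2,\dots,t_\delta$. Regard $F$ as a function field of one variable over $\R(t_2,\dots,t_\delta)$, and take a place at which $f$ vanishes. There $df_j/f_j$ has the integer residue $\ord f_j$, and $dh$ has residue zero. So $\sum\gamma_j\ord f_j=0$. Applying $\theta$ gives $\ord f=0$, a contradiction.
\end{proof}

\subsection{Maximizers are algebraic}

\begin{lemma}\label{lem:max}
Let $Y\subset\R^2\times(0,\infty)^L$ be semialgebraic, with fibers $Y_b$ for $b\in\R^2$. Let $\Phi(w)=\sum_{j=1}^L\gamma_j\log w_j$, where the $\gamma_j$ are linearly independent over $\Q$. Let $(b(s),w(s))$ be an analytic curve such that $w(s)$ maximizes $\Phi$ on $Y_{b(s)}$ for every $s$. Then each function $w_j$ is algebraic over the field generated over $\R$ by the two components of $b$.
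\end{lemma}

\begin{proof}
Let $\Sigma$ be the set of $(b,w)\in Y$ with the following property. For every $\eta>0$ there is $r>0$ such that
\begin{equation}\label{eq:crit}
\sum_j\gamma_j\frac{\tilde w_j-w_j}{w_j}\le\eta\,|\tilde w-w|
\qquad\text{for all }\tilde w\in Y_b\text{ with }|\tilde w-w|<r .
\end{equation}
By (S1), $\Sigma$ is semialgebraic. The left side of \eqref{eq:crit} equals $\Phi(\tilde w)-\Phi(w)+o(|\tilde w-w|)$. So $\Sigma$ contains every maximizer, and in particular our curve.

We claim that each fiber $\Sigma_b$ is finite. Otherwise, by (S2), it contains a non-constant analytic arc $\omega(\tau)$ whose coordinates generate a field $F$ of transcendence degree one. Apply \eqref{eq:crit} with $w=\omega(\tau)$ and $\tilde w=\omega(\tau\pm\tau_1)$, and let $\tau_1\to0$. This shows that $\sum\gamma_j\,d\omega_j/\omega_j$ vanishes along the arc. By \eqref{eq:ker} this form is zero in $\Omega_F$. For a given $j$, choose $\theta$ with $\theta(\gamma_j)=1$ and $\theta(\gamma_i)=0$ for $i\ne j$. Lemma~\ref{lem:ax} gives $d\omega_j=0$. Thus the arc is constant, a contradiction.

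Let $Z\subset\R^2$ be the Zariski closure of the curve $b(s)$. Its dimension is the transcendence degree $\delta$ of $\R(b)$. The curve $(b(s),w(s))$ lies in $\Sigma\cap(Z\times\R^L)$. By the claim and (S3), the Zariski closure of this set has dimension at most $\delta$. Hence $\R(b,w)$ also has transcendence degree $\delta$.
\end{proof}

\subsection{The shape of the extremal trajectory}

\begin{lemma}\label{lem:shape}
Along $z_*$, all $x_e$ are constant.
\end{lemma}

\begin{proof}
Let $Y$ be the projection of $X$ to the variables $b$ and $w=(x,y)$. It is semialgebraic by (S1). By Lemmas~\ref{lem:ext} and~\ref{lem:max}, the field $F$ generated by the functions $p,\rho,x_e,y_e$ along $z_*$ is algebraic over $\R(p,\rho)$. So its transcendence degree $\delta$ is at most two. By \eqref{eq:sys}, the closed forms
\[
\omega_e=\frac{dy_e}{y_e}+\beta\,\frac{dx_e}{x_e}
\]
vanish along the curve. Fix a $\Q$-linear map $\theta$ with $\theta(1)=0$ and $\theta(\beta)=1$.

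If $\delta\le1$, then $\omega_e=0$ by \eqref{eq:ker}, and Lemma~\ref{lem:ax} gives $dx_e=0$.

Suppose that $\delta=2$. Put $h=1+p^2-\rho/\beta$. From \eqref{eq:sys},
\begin{equation}\label{eq:h}
h'=2ph,\qquad \rho'=2(1-\beta)p\rho .
\end{equation}
The functions $\rho$ and $h$ are algebraically independent, because $\rho$ and $p$ are. Therefore
\[
\omega_0=\frac{d\rho}{\rho}-(1-\beta)\frac{dh}{h}
\]
is a non-zero closed form, and it vanishes along the curve. By \eqref{eq:ker}, $\omega_e=f_e\omega_0$ with $f_e\in F$. Exterior differentiation gives $df_e\wedge\omega_0=0$, so $df_e$ is a multiple of $\omega_0$. Hence $f_e'=0$, and $f_e$ is a real constant. This step also follows Ax \cite{Ax}.

Now apply Lemma~\ref{lem:ax} to the relation $\omega_e-f_e\omega_0=0$. We obtain
\[
\frac{dx_e}{x_e}=\theta(f_e)\frac{d\rho}{\rho}-\theta\bigl((1-\beta)f_e\bigr)\frac{dh}{h}.
\]
Together with \eqref{eq:h}, this gives $x_e=C_e\rho^{\nu_e}$ with constants $C_e>0$ and $\nu_e\in\R$. Since $\rho$ is not constant, \eqref{eq:sumx} shows that $\sum g_eC_e\rho^{\nu_e}=M$ for all $\rho$ in an interval. Differentiating twice with respect to $\log\rho$ gives $\sum g_eC_e\nu_e^2\rho^{\nu_e}=0$. Hence all $\nu_e$ are zero.
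\end{proof}

\section{Proof of the conjecture}\label{sec:proof}

\subsection{Motions with constant shape}

We need the classical description of homographic motions, but for arbitrary couplings. The argument uses Gram matrices in the manner of Alain Albouy and Alain Chenciner \cite{AC}. It does not require $\alpha$ to be irrational.

\begin{lemma}\label{lem:rot}
Let $\alpha\neq2$, and consider an admissible trajectory on which all $x_e$ are constant. Assume that $d\le3$ or that $b\not\equiv(0,1)$. Then $v=Ju$, where $J$ is a constant antisymmetric matrix of operator norm one.
\end{lemma}

\begin{proof}
The matrix $B=u\T u$ is constant, because the $x_e$ determine it. By \eqref{eq:sys}, the $y_e$ and $S=A-1$ are constant too. Put $\Lambda=1+\rho S$, so that $v'=-u\Lambda$. The equations $B'=0$ and $B''=0$ say that $C=u\T v$ is antisymmetric and that
\[
2v\T v=B\Lambda+\Lambda B .
\]
Since $(v\T v)'=C\Lambda-\Lambda C$, one more differentiation gives
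\[
2\rho\,(CS-SC)=\rho'\,(BS+SB).
\]
Multiply by $S$ and take the trace. We get $\rho'\,|uS|^2=0$, where $|uS|^2=\tr(SBS)$ is constant. If $b\not\equiv(0,1)$, then $\rho$ is not constant, so $uS=0$ and $u''=-u$. If $b\equiv(0,1)$, then $u''=-uA$. In both cases $u''=-u\Lambda_0$, where $\Lambda_0$ is the constant positive definite matrix $1$ or $A$.

Let $\lambda_j^2$, with $\lambda_j>0$, be the distinct eigenvalues of $\Lambda_0$, and let $\Pi_j$ be the spectral projections. Then
\[
u_j:=u\Pi_j=a_j\cos\lambda_js+b_j\sin\lambda_js
\]
with constant matrices $a_j,b_j$. Let $W_j\subset\R^d$ be the span of their columns. Every product $u_j\T u_l=\Pi_jB\Pi_l$ is constant.

For $j\ne l$, the frequencies $|\lambda_j-\lambda_l|$ and $\lambda_j+\lambda_l$ are distinct and non-zero. So $a_j\T a_l$, $a_j\T b_l$, $b_j\T a_l$ and $b_j\T b_l$ all vanish, that is, $W_j\perp W_l$.

For $j=l$, we get $a_j\T a_j=b_j\T b_j$ and $a_j\T b_j+b_j\T a_j=0$. Hence $|a_j\xi+b_j\eta|=|b_j\xi-a_j\eta|$ for all $\xi,\eta\in\R^n$. Therefore
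\[
J_j(a_j\xi+b_j\eta)=b_j\xi-a_j\eta
\]
is a well defined isometry of $W_j$ with $J_j^2=-1$. In particular $J_j$ is antisymmetric, $\dim W_j$ is even, and $u_j'=\lambda_jJ_ju_j$.

Exactly one $W_j$ is non-zero. This is clear if $\Lambda_0=1$. Otherwise $d\le3$, and there is no room for two orthogonal planes. Extend the corresponding $J_j$ by zero on $W_j^\perp$, and call the result $J$. Then $v=\lambda_jJu$ and $|Ju|=|u|$. Since $|u|=|v|=1$, we have $\lambda_j=1$.
\end{proof}

\subsection{Irrational exponents}

\begin{proof}[Proof of the Proposition]
Take the given trajectory as $z_0=(u_0,v_0,\dots)$, and let $z_*=(u_*,v_*,\dots)$ be the trajectory of Lemma~\ref{lem:ext}. The two have the same $b(s)$ and the same angular momentum $c$. By Lemmas~\ref{lem:shape} and~\ref{lem:rot}, $v_*=Ju_*$ with $J$ antisymmetric of operator norm one.

For any $u$ and $v$, antisymmetry of $J$ gives
\[
\langle Ju,v\rangle=\tfrac12\tr\bigl(J\T(vu\T-uv\T)\bigr).
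\]
The right side depends only on the angular momentum. Therefore
\[
\langle Ju_0,v_0\rangle=\langle Ju_*,v_*\rangle=|v_*|^2=1 .
\]
But $|Ju_0|\le1$ and $|v_0|=1$. So equality holds in the Cauchy--Schwarz inequality, and $v_0=Ju_0$ for all $s$. Then $u_0(s)=e^{(s-s_1)J}u_0(s_1)$ is a rigid rotation, and all $x_e$ are constant along $z_0$.
\end{proof}

By section~\ref{sec:nec}, a motion with constant $\mu$ either has $k=0$ or gives an admissible trajectory. In the second case $b\not\equiv(0,1)$ if $I$ is not constant. The Proposition thus shows that the ratios $r_e^2/I=x_e$ are constant. This proves Theorem~\ref{th:irr}.

\subsection{Rational exponents}

A motion stays in the span of its initial positions and velocities, which has dimension at most $2N$. So it suffices to consider two cases: $d=3$, and $d=2N$ with non-constant $I$.

Let $\mathcal E_N$ be the set of $\alpha>0$ for which there exist
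\begin{itemize}
\item positive masses, and vectors $\varepsilon_i$ satisfying \eqref{eq:eps};
\item an admissible point $z$ at which some $x_e'$ is not zero, either with $d=3$, or with $d=2N$ and $b\neq(0,1)$.
\end{itemize}
By Lemma~\ref{lem:alg} and (S1), $\mathcal E_N$ is a semialgebraic subset of $\R$. It is therefore a finite union of points and intervals. By the Proposition it contains no irrational number. Hence it is a finite set of rationals.

A non-homographic motion with constant $\mu$, in either of the two cases, provides such a point $z$. So its exponent lies in $\mathcal E_N$. This proves Theorem~\ref{th:fin}.

For the Corollary, let $I$ be constant, and let $E$ be the energy. The Lagrange--Jacobi identity $\ddot I=4E+(4-2\alpha)U$ shows that $U$ is constant, since $\alpha\ne2$. So $\mu$ is constant, and the motion is homographic by Theorem~\ref{th:fin}. We have $k>0$, since the bodies cannot stay at rest. Lemma~\ref{lem:rot} gives $u'=Ju$, and $s$ is an affine function of $t$. Thus the motion is a uniform rigid rotation.

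\subsection{The logarithmic potential}

For the potential \eqref{eq:log} we again have $\mu=U(u)$, and \eqref{eq:sigma} and \eqref{eq:saari} hold with $\alpha=0$. Put $G=\sum g_e$, $y_e=g_e/G$ and $\rho=GI/k^2$. Then $\nabla U(u)=-G\,uA$. So a motion with constant $\mu$ and $k>0$ gives an admissible trajectory of \eqref{eq:sys} with $\alpha=\beta=0$.

Assume first that the $g_e$ are linearly independent over $\Q$. Define $X$ as before, but with the $y_e$ fixed at the values $g_e/G$, and take
\[
\Phi=\sum_e g_e\log x_e .
\]
Along an admissible trajectory, $0=(|v|^2)'=-\rho\,\Phi'/G$. So $\Phi$ is a first integral on $X$, and the proof of Lemma~\ref{lem:ext} gives an extremal trajectory $z_*$. By Lemma~\ref{lem:max} with $w=x$, the field $F=\R(p,\rho,x)$ along $z_*$ is algebraic over $\R(p,\rho)$.

The closed form $\omega=\sum g_e\,dx_e/x_e$ vanishes along the curve. For each $e$, let $\theta_e:\R\to\Q$ be a $\Q$-linear map that sends $g_e$ to $1$ and the other products of masses to $0$. If $\delta\le1$, then $\omega=0$, and Lemma~\ref{lem:ax} gives $dx_e=0$.

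If $\delta=2$, put $h=(1+p^2)/\rho$. Then $h'=-2p=-\rho'/\rho$. So $\omega_0=d\rho/\rho+dh$ is a non-zero closed form that vanishes along the curve. As in Lemma~\ref{lem:shape}, $\omega=f\omega_0$ with a real constant $f$. Apply Lemma~\ref{lem:ax} to $\omega-f\,d\rho/\rho=d(fh)$. It gives $x_e=C_e\rho^{\theta_e(f)}$, and \eqref{eq:sumx} again forces all the exponents to vanish.

In both cases $z_*$ has constant shape. Lemma~\ref{lem:rot} and the proof of the Proposition now apply without change.

Finally, as in the previous subsection, consider the set of mass vectors for which the conclusion of the Proposition fails. It is semialgebraic. We have just shown that it is covered by the countably many quadrics $\sum n_{ij}m_im_j=0$ with integer coefficients not all zero. By Baire's theorem and analyticity, each of its finitely many cells lies in one of these quadrics.

If $I$ is constant, then $\ddot I=4E+4U-2G$ shows that $U$ and $\mu$ are constant, and the proof of the Corollary applies. This proves Theorem~\ref{th:log}.

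\section{Discussions}\label{sec:disc}

Theorems~\ref{th:irr} and~\ref{th:fin} settle the homographic conjecture in the plane and in space, for all $N$ and all positive masses, except for finitely many rational exponents for each $N$. In particular it holds for all sufficiently large and all sufficiently small $\alpha>0$, and for every $\alpha\neq1$ close enough to $1$. The proofs remain valid if the products $m_im_j$ in \eqref{eq:U} are replaced by arbitrary positive constants. Positivity is essential for the compactness in Lemma~\ref{lem:ext}, in agreement with the negative-mass counterexamples of \cite{Roberts}.

We have not proved the Newtonian case. For $\alpha=1$ the first integrals $\kappa_e^2=y_e^2x_e$ are algebraic. The weights in \eqref{eq:Phi} are then dependent over $\Q$, and Lemma~\ref{lem:max} no longer applies. What Theorem~\ref{th:fin} says about this case is that a Newtonian counterexample in the plane or in space, if one exists, cannot be continued to nearby exponents, whatever adjustment is made to the masses and the initial conditions.

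We have also not determined the set $\mathcal E_N$. It is computable in principle for each $N$. One adds Lie derivatives in Lemma~\ref{lem:alg} until the ideal stops growing, and then eliminates the quantifiers. We do not expect this to be practical.

Motions with constant $I$ in dimension $d\ge4$ are not covered. Lemma~\ref{lem:shape} still holds for them. However, the extremal trajectory may then be a relative equilibrium with several frequencies, and the Cauchy--Schwarz argument no longer determines the given motion.

\begin{thebibliography}{99}

\bibitem{AC} A.~Albouy and A.~Chenciner, Le probl\`eme des $n$ corps et les distances mutuelles, \emph{Invent. Math.} \textbf{131} (1998), 151--184.

\bibitem{Ax} J.~Ax, On Schanuel's conjectures, \emph{Ann. of Math.} \textbf{93} (1971), 252--268.

\bibitem{BCR} J.~Bochnak, M.~Coste and M.-F.~Roy, \emph{Real Algebraic Geometry}, Springer, 1998.

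\bibitem{DFPS} F.~Diacu, T.~Fujiwara, E.~P\'erez-Chavela and M.~Santoprete, Saari's homographic conjecture of the three-body problem, \emph{Trans. Amer. Math. Soc.} \textbf{360} (2008), 6447--6473.

\bibitem{DPS} F.~Diacu, E.~P\'erez-Chavela and M.~Santoprete, Saari's conjecture for the collinear $n$-body problem, \emph{Trans. Amer. Math. Soc.} \textbf{357} (2005), 4215--4223.

\bibitem{FFOT1} T.~Fujiwara, H.~Fukuda, H.~Ozaki and T.~Taniguchi, Saari's homographic conjecture for planar equal-mass three-body problem under a strong force potential, arXiv:1107.2178.

\bibitem{FFOT2} T.~Fujiwara, H.~Fukuda, H.~Ozaki and T.~Taniguchi, Saari's homographic conjecture for planar equal-mass three-body problem in Newton gravity, arXiv:1202.0893.

\bibitem{FFOT3} T.~Fujiwara, H.~Fukuda, H.~Ozaki and T.~Taniguchi, Saari's homographic conjecture for general masses in planar three-body problem under Newton potential and a strong force potential, arXiv:1503.00407.

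\bibitem{McCord} C.~McCord, Saari's conjecture for the planar three-body problem with equal masses, \emph{Celestial Mech. Dynam. Astronom.} \textbf{89} (2004), 99--118.

\bibitem{MC} A.~Mitra and P.~M.~Cao, Saari's conjecture for four equal masses in the plane, arXiv:2612.01111.

\bibitem{Moeckel1} R.~Moeckel, A computer-assisted proof of Saari's conjecture for the planar three-body problem, \emph{Trans. Amer. Math. Soc.} \textbf{357} (2005), 3105--3117.

\bibitem{Moeckel2} R.~Moeckel, A proof of Saari's conjecture for the three-body problem in $\R^d$, \emph{Discrete Contin. Dyn. Syst. Ser. S} \textbf{1} (2008), 631--646.

\bibitem{Roberts} G.~E.~Roberts, Some counterexamples to a generalized Saari's conjecture, \emph{Trans. Amer. Math. Soc.} \textbf{358} (2006), 251--265.

\bibitem{Saari1970} D.~G.~Saari, On bounded solutions of the $n$-body problem, in \emph{Periodic Orbits, Stability and Resonances} (G.~E.~O.~Giacaglia, ed.), Reidel, 1970.

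\bibitem{Saari2005} D.~G.~Saari, \emph{Collisions, Rings, and Other Newtonian $N$-Body Problems}, CBMS Regional Conference Series in Mathematics 104, Amer. Math. Soc., 2005.

\bibitem{SS} T.~Schmah and C.~Stoica, Saari's conjecture is true for generic vector fields, arXiv:math/0510012.

\bibitem{Tibboel} P.~Tibboel, A proof of Saari's conjecture, arXiv:2212.09718; A proof of Saari's homographic conjecture, arXiv:2212.10148.

\bibitem{Zhou} Q.~Zhou, Equilibrium finiteness and Saari's conjecture for the planar circular restricted $N$-body problem, arXiv:2611.33570.

\end{thebibliography}

\end{document}
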